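# The number of indecomposable summands in tensor powers for reductive groups in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any finite-dimensional representation of a connected reductive group in characteristic $p>0$. We prove an asymptotic formula, with a power-saving error, for the number of indecomposable summands of $W^{\otimes k}$. The power of $k$ is determined by the sum of the dimensions of the restricted simple modules. The amplitude is a positive, real-analytic, multiplicatively $p^2$-periodic function times an explicit periodic factor. Such a formula was previously known for the natural module of $\mathrm{SL}_2$, where we also sharpen the error term. We do not assume that $W$ is tilting or that $p$ is large.

## 1. Introduction

Let $\mathbb F$ be algebraically closed of characteristic $p>0$. Modules are rational and finite-dimensional. Let $b(M)$ be the number of indecomposable summands of $M$, counted with multiplicity, and put $b_k(W)=b(W^{\otimes k})$.

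### Previous results

Coulembier, Ostrik and Tubbenhauer [COT, Theorem 1.4] proved that for every representation $W$ of an affine group scheme,
$$\lim_{k\to\infty} b_k(W)^{1/k}=\dim W. \tag{1.1}$$

For $\mathrm{SL}_2$, with natural module $V$ and $\delta_p=1-\log_{p^2}\frac{p+1}2$, the following are known.

- Coulembier, Etingof, Ostrik and Tubbenhauer [CEOT] proved $b_k(V)\asymp k^{-\delta_p}2^k$. A heuristic of Etingof in [COT] had predicted the exponent for $p=2$.
- For $p=2$, Larsen [L1] and [CEOT] obtained a log-periodic asymptotic formula for $b_k(V)$. Larsen also gave a lower bound for tilting modules.
- For odd $p$, Sheu [S] proved $b_k(T)\asymp k^{-\delta_p}(\dim T)^k$ for nontrivial tilting modules $T$.
- For odd $p$, Lahiri and Sheu [LS] proved $b_k(V)=2^kk^{-\delta_p}\omega(k)(1+O(k^{-1/2}))$, with $\omega$ smooth, positive and multiplicatively $p^2$-periodic. They expect their method to extend to tilting $\mathrm{SL}_2$-modules.

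For the non-tilting module $\mathrm{Sym}^2V$ in characteristic $2$, [CEOT, §1] remarks that obtaining asymptotic formulas "might be very hard".

In higher rank, the order of growth is known in characteristic zero [Bi, CEO], for linearly reductive groups [L2], and for tilting modules of quantum groups at complex roots of unity [OT]. To our knowledge, the power of $k$ has not been determined for any simple group of rank at least two in characteristic $p$.

### New results

Let $G\neq1$ be simply connected and semisimple. Call a $G$-module *almost faithful* if its scheme-theoretic kernel is central.

This covers every representation $W$ of every connected reductive group. Indeed, replace the group by its image in $\mathrm{GL}(W)$. Its central torus acts by scalars on each indecomposable module, so passing to the derived group does not change $b_k(W)$. If the derived group is trivial, then $b_k(W)=(\dim W)^k$. Otherwise let $G$ be its simply connected cover.

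Let $X$ be the weight lattice, $X_r$ the set of $p^r$-restricted weights, and $L(\mu)$ the simple module of highest weight $\mu$. Regard characters as functions on the compact torus $\mathbb T=\mathrm{Hom}(X,U(1))$. Let $Z\subset\mathbb T$ be the finite subgroup on which all roots are trivial. Put
$$\Lambda=\sum_{\mu\in X_1}\operatorname{ch}L(\mu),\qquad
\delta=\frac12\dim G-\frac12\log_p\sum_{\mu\in X_1}\dim L(\mu),$$
$$\gamma(z)=\prod_{j\ge0}\frac{\Lambda(z^{p^j})}{\Lambda(1)}\qquad(z\in Z).$$
Since $X_1$ contains $0$ and the fundamental weights, $|\Lambda(z)|<\Lambda(1)$ for $z\ne1$. So $\gamma(z)$ is a finite product if $z$ has $p$-power order, and is zero otherwise.

For an almost faithful module $W$ of dimension $d$, put $w=d^{-1}\operatorname{ch}W$ and
$$Q_W(\xi)=\frac1d\sum_\mu\dim W_\mu\,\langle\mu,\xi\rangle^2,\qquad
\Gamma_W=\{z\in Z:|w(z)|=1\},$$
$$\kappa_W(k)=\sum_{z\in\Gamma_W}\gamma(z)w(z)^{-k}.$$
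Here $Q_W$ is a positive definite Weyl-invariant quadratic form on $X_{\mathbb R}^*$.

**Theorem A.** There is $\varepsilon>0$, depending only on $G$ and $p$, with the following property. For each positive definite Weyl-invariant form $Q$ there is a real-analytic function $\omega_Q:(0,\infty)\to(0,\infty)$, with $\omega_Q(p^2t)=\omega_Q(t)$, such that every almost faithful $G$-module $W$ satisfies
$$b_k(W)=\kappa_W(k)\,\omega_{Q_W}(k)\,k^{-\delta}\,(\dim W)^k\,\bigl(1+O(k^{-\varepsilon})\bigr).$$
The sequence $\kappa_W$ is periodic and strictly positive, and it equals $1$ if $p\nmid|\Gamma_W|$. Moreover $\omega_{cQ}(t)=c^{-\delta}\omega_Q(ct)$ for $c>0$, so for simple $G$ one function governs all $W$.

For example, for $\mathrm{SL}_3$ we get $\delta=4-\frac12\log_215$ when $p=2$, and $\delta=4-\frac12\log_383$ when $p=3$.

For the natural module of $\mathrm{SL}_n$, Schur–Weyl duality identifies $b_k$ with $\sum_\lambda\dim D^\lambda$ [E]. Here $D^\lambda$ runs over the simple $\mathbb FS_k$-modules labelled by $p$-regular partitions with at most $n$ rows. Theorem A therefore gives the asymptotics of this sum for every fixed $n\ge2$ and every $p$.

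The main structural input is the following. Write $G_r$ for the $r$-th Frobenius kernel.

**Theorem B.** Let $W$ be almost faithful. There are $C,c>0$ such that for all $k,r\ge0$ we have $W^{\otimes k}\cong P\oplus M$, where $P$ is tilting and projective over $G_r$, and
$$\dim M\le C\exp(-ck/p^{2r})\,(\dim W)^k.$$

In rank one we obtain a sharper formula.

**Theorem C.** Let $G=\mathrm{SL}_2$, so that $\delta=\delta_p$, and let $\omega=\omega_{Q_V}$. For an almost faithful module $W$ of dimension $d$, put $t=\frac kd\sum_{n\in\mathbb Z}n^2\dim W_n$. Let $\iota$ be $1$, $-1$ or $0$ according as the weights of $W$ are all even, all odd, or of both parities. Then
$$\frac{b_k(W)}{d^k\,t^{-\delta}}=
\begin{cases}
\omega(t)+\iota^k\,t^{-1/2}\omega_-(t)+O(k^{-1}),&p\text{ odd},\\[1mm]
(1-\iota^k/3)\,\omega(t)+O(k^{-1}),&p=2.
\end{cases}$$
Here $\omega_-$ is continuous, multiplicatively $p^2$-periodic and independent of $W$.

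The case $W=V$ recovers the asymptotic formula of [LS] and adds its second term. The case $p=2$, $t=8k/3$, $\iota=1$ settles the question about $\mathrm{Sym}^2V$. In higher rank we give no closed formula for $\omega_Q$, and we do not claim that it is nonconstant.

### Method

We work in the Green ring completed in the dimension norm, as Benson and Symonds do for finite groups [BS]. Theorem B is an analogue of the Bryant–Kovács theorem [BK]. It turns Fourier estimates for characters, of the kind used by Biane [Bi], into estimates for decompositions (§3). Restriction to $G_r$ with $p^{2r}\asymp k$ produces the exponent $\delta$ (§4). Lindeberg's replacement method then compares $p^2k$ tensor factors with $k$ Frobenius-twisted factors, which gives the periodicity (§5). Neither tilting character formulas nor Donkin's tilting module conjecture are used.

## 2. Preliminaries

Let $l$ be the rank and $N$ the number of positive roots, so $\dim G=l+2N$. Fix a Weyl-invariant Euclidean norm on $X_{\mathbb R}$. Let $X^+$ be the dominant weights and $R$ the ring of Weyl invariants in $\mathbb C[X]$. Write $A$ for the Weyl denominator and $\chi(\lambda)$ for Weyl's character, defined for all $\lambda\in X$. A superscript $(r)$ denotes Frobenius twist.

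Positive constants $c,C$ may change from line to line. "Vanishes to order $j$" means to order at least $j$.

### 2.1 Tilting modules and tame modules

We use the following standard facts ([D]; [J, II.3, II.10, II.E]).

- Tilting modules are closed under tensor products, duals and summands, and $\mathrm{Ext}^1_G$ vanishes between them. The characters of the indecomposable ones, $T(\lambda)$ for $\lambda\in X^+$, form a basis of $R$.
- The Steinberg module $\mathrm{St}_r=L((p^r-1)\rho)=T((p^r-1)\rho)$ is self-dual, has character $A^{(r)}/A$, and satisfies $\mathrm{St}_{r+s}=\mathrm{St}_r\otimes\mathrm{St}_s^{(r)}$. We write $\mathrm{St}=\mathrm{St}_1$.
- $T(\lambda)$ is projective (equivalently, injective) over $G_r$ if and only if $\lambda\in(p^r-1)\rho+X^+$. In that case $T(\lambda)\otimes T^{(r)}$ is tilting for every tilting module $T$.

Since $T(\lambda)$ is a summand of a tensor product of $O(|\lambda|)$ fundamental tilting modules,
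$$\dim T(\lambda)\le e^{C|\lambda|}.\tag{2.1}$$

Let $\mathcal T_r$ be the class of tilting modules that are projective over $G_r$. By highest weights, these are exactly the summands of the modules $\mathrm{St}_r\otimes T$ with $T$ tilting. It follows that
$$P\in\mathcal T_s,\ T\in\mathcal T_j\quad\Longrightarrow\quad P\otimes T^{(s)}\in\mathcal T_{s+j}.\tag{2.2}$$

Call a module $M$ *$r$-tame* if $\mathrm{St}_r\otimes M$ is tilting. Equivalently, tensoring with $M$ preserves $\mathcal T_r$. The $r$-tame modules are closed under sums, summands and tensor products, and they are also $(r+1)$-tame. If $T$ is tilting and $s\le r$, then $T^{(s)}$ is $r$-tame.

There is a constant $c_*>0$ such that
$$\text{every module whose weights have norm}\le c_*p^r\text{ is $r$-tame.}\tag{2.3}$$
Indeed, choose $c_*$ so that $(p^r-1)\rho+\mu$ is dominant for all such weights $\mu$. Then $\mathrm{St}_r\otimes M=\operatorname{ind}_B^G((p^r-1)\rho\otimes M)$ has a good filtration by Kempf's vanishing theorem, and so does its dual.

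### 2.2 The Green algebra

Let $\mathcal B_0$ be the complexified Green ring. It has a basis of classes $[M]$ of indecomposable modules, and its product is the tensor product. For $x=\sum x_M[M]$ put
$$\|x\|=\sum|x_M|\dim M,\qquad \|x\|_\#=\sum|x_M|,\qquad b(x)=\sum x_M.$$
The completion $\mathcal B$ for $\|\cdot\|$ is a commutative Banach algebra, and $|b(x)|\le\|x\|_\#\le\|x\|$. Frobenius twist is an isometric endomorphism of $\mathcal B$. We write $x\ge0$ if all $x_M\ge0$. The norm is additive and multiplicative on such elements. For $x\in\mathcal B_0$, let $\hat x\in R$ be its character.

Let $\mathcal I_r\subset\mathcal B_0$ be the span of $\mathcal T_r$. Let $\pi_r$ be the projection of $\mathcal B$ that deletes all basis elements outside $\mathcal T_r$. The character map identifies $\mathcal I_0$ with $R$, and $\mathcal I_r$ is an ideal of $\mathcal I_0$. Thus $f\in R$ acts on $\mathcal I_r$. Denote this action by $f\cdot x$ and its operator norm by $\|f\|_r$.

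Tilting modules are determined by their characters. So if $M$ is $r$-tame, then
$$[M]x=(\operatorname{ch}M)\cdot x\quad(x\in\mathcal I_r),\qquad \|\operatorname{ch}M\|_r=\dim M.\tag{2.4}$$

**Lemma 2.1.** For all large $r$ and all $\lambda\in X^+$, we have $\|\chi(\lambda)\|_r\le Cp^{rN}e^{C|\lambda|/p^r}$.

*Proof.* Choose monomials $e^{\nu_1}=1,\dots,e^{\nu_n}$ that generate $\mathbb C[X]$ as an $R$-module. For each fundamental weight $\varpi$, express multiplication by $e^\varpi$ on these generators by a matrix over $R$. Multiplying these matrices gives, for $\eta\in X^+$,
$$e^\eta=\sum_if_{\eta,i}\,e^{\nu_i},\qquad f_{\eta,i}\in R,\qquad\sum_i\|f_{\eta,i}\|_0\le e^{C|\eta|}.$$

Put $s=r-r_1$, with $r_1$ a constant, and write $\lambda=\lambda_0+p^s\eta$ with $\lambda_0\in X_s$. The map $e^\mu\mapsto\chi(\mu)$ is $R$-linear, so
$$\chi(\lambda)=\sum_if_{\eta,i}^{(s)}\,\chi(\lambda_0+p^s\nu_i).$$
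Each $\chi(\lambda_0+p^s\nu_i)$ is zero or, up to sign, the character of a Weyl module with weights $O(p^s)$. That module has dimension $O(p^{rN})$, and by (2.3) it is $r$-tame if $r_1$ is large enough. Also $\|f^{(s)}\|_r\le\|f\|_0$ for all $f\in R$, by (2.4) applied to twisted tilting modules. The lemma follows. ∎

### 2.3 Fourier estimates

A *walk* is an element $u\ge0$ of $\mathcal B_0$ with $\|u\|=1$. Its character is a Weyl-invariant probability distribution on $X$, so it has mean zero. By Hoeffding's inequality, the coefficient of $e^\lambda$ in $\hat u^k$ is at most $e^{-c|\lambda|^2/k}$. In particular,
$$\text{the coefficient of }[T(\lambda)]\text{ in }u^k\text{ is at most }e^{-c|\lambda|^2/k}.\tag{2.5}$$

Let $Q_u$ be the covariance form and $\Gamma_u=\{\zeta\in\mathbb T:|\hat u(\zeta)|=1\}$. This group is the annihilator of the differences of weights of $u$. If it is finite, then $Q_u$ is positive definite.

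Call $u$ *admissible* if the direct sum of the modules occurring in it is almost faithful. Then each root vector of $\operatorname{Lie}G$ acts nontrivially on that sum. So each root is a difference of weights, and $\Gamma_u\subset Z$. Note that $A$ vanishes to order $N$ at each point of $Z$.

**Lemma 2.2.** Let $u$ be a walk with $\Gamma_u$ finite.

(a) Let $g\in R$, and suppose that $Ag$ vanishes to order $N+j$ on $\Gamma_u$. For each $K>0$, the coefficient of $\chi(\lambda)$ in $g\hat u^m$ is
$$O_K\bigl(m^{-(l+N+j)/2}e^{-K|\lambda|/\sqrt m}\bigr).$$

(b) Suppose that $u$ is admissible, and write $\hat u^m=\sum_{\lambda\in X^+}a_m(\lambda)\chi(\lambda)$. Then $a_m$ is supported on the coset $X(m)=\{\lambda:e^\lambda=\hat u^m\text{ on }\Gamma_u\}$. Uniformly for dominant $\lambda\in X(m)$,
$$m^{(l+N)/2}a_m(\lambda)=\psi(\lambda/\sqrt m)+o(1),$$
where $\psi$ is continuous and is strictly positive on the open dominant chamber.

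(c) In (b), $\max(-a_m(\lambda),0)\le o(1)\,m^{-(l+N)/2}e^{-|\lambda|/\sqrt m}$, uniformly in $\lambda$.

*Proof.* (a) We may assume that $m$ is large. The coefficient is $\int_{\mathbb T}Ag\,\hat u^me^{-\lambda-\rho}$. The integrand is a Laurent polynomial, so we may translate $\mathbb T$ by $\exp\xi'$ for any real $\xi'$. Choose $|\xi'|=K/\sqrt m$ with $\langle\lambda+\rho,\xi'\rangle=|\lambda+\rho|\,|\xi'|$.

For $z\in\Gamma_u$ and small $\xi,\xi'$,
$$\hat u(z\exp(i\xi+\xi'))=\hat u(z)\exp\bigl(\tfrac12Q_u(i\xi+\xi')+O(|\xi|^3+|\xi'|^3)\bigr).$$
Using compactness away from $\Gamma_u$, we get for all $\zeta\in\mathbb T$
$$|\hat u(\zeta\exp\xi')|\le\exp\bigl(-c\operatorname{dist}(\zeta,\Gamma_u)^2+C|\xi'|^2\bigr).$$
Also $|(Ag)(\zeta\exp\xi')|\le C(\operatorname{dist}(\zeta,\Gamma_u)+|\xi'|)^{N+j}$. Integration gives (a).

(b) We have $a_m(\lambda)=\int_{\mathbb T}\hat u^me^{-\lambda}\prod_{\alpha>0}(1-e^{-\alpha})$. Translation by $z\in\Gamma_u$ multiplies the integrand by $\hat u(z)^me^{-\lambda}(z)$. This proves the support statement, and shows that all points of $\Gamma_u$ contribute equally when $\lambda\in X(m)$.

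Rescale by $\sqrt m$ near $1$. Since $|e^{-\lambda}|=1$, dominated convergence gives the uniform limit
$$\psi(\nu)=c\int\prod_{\alpha>0}i\langle\alpha,\xi\rangle\;e^{-Q_u(\xi)/2-i\langle\nu,\xi\rangle}\,d\xi
=c'\prod_{\alpha>0}(-\partial_\alpha)\,e^{-Q^*(\nu)/2},$$
where $Q^*$ is the form dual to $Q_u$. This is $e^{-Q^*(\nu)/2}$ times a skew-invariant polynomial of degree $N$. Such a polynomial equals its leading term, which here is $c'\prod_{\alpha>0}Q^*(\alpha,\nu)$. This is positive on the open chamber.

(c) By (b), the left side is uniformly $o(m^{-(l+N)/2})$. Take the geometric mean of this bound and the bound in (a) with $g=1$ and $K=2$. ∎

## 3. Tensor powers are almost tilting

Throughout §§3–4, $u$ is an admissible walk.

**Lemma 3.1.** For each fixed $r$, the norm $\|(1-\pi_r)u^k\|$ decays exponentially in $k$.

*Proof.* We use the following observation twice.

$(*)$ If all modules in a walk $v$ are $s$-tame, then $\|(1-\pi_s)v^k\|$ is submultiplicative in $k$. Hence it decays exponentially as soon as $\pi_sv^n\ne0$ for some $n\ge1$.

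Let $W$ be the sum of the modules occurring in $u$. Increase $r$ so that $r\ge1$ and $W$ is $r$-tame. By $(*)$, it suffices to find a nonzero summand in $\mathcal T_r$ of some tensor power of $W$.

*Step 1: subquotients.* The weights of $P=\mathrm{St}_r\otimes\mathrm{St}_r$ lie in the root lattice, so $P$ is a module for the image of $G$ in $\mathrm{SL}(W)$. Every such module is a subquotient of a sum of tensor powers of $W\oplus W^*$ [M, Theorem 4.14]. Since $W^*\cong\bigwedge^{\dim W-1}W$, the module $P$ is a subquotient of a finite direct sum $Y$ of tensor powers of $W$.

Thus $Y$ has a three-step filtration whose associated graded module $E$ has $P$ as a summand. Put $D=\dim Y$, and choose $s\ge r$ such that $E$ is $s$-tame. For large $n$, the summand $T(2n(p^r-1)\rho)$ of $P^{\otimes n}$ lies in $\mathcal T_s$. So $(*)$ gives
$$E^{\otimes n}=P_n\oplus M_n,\qquad P_n\in\mathcal T_s,\qquad\dim M_n\le Ce^{-cn}D^n.$$

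By (1.1) applied to $E$, we have $b(P_n)\ge D^ne^{-o(n)}$. Only $O(n^l)$ highest weights occur. So some $T_n=T(\lambda_n)$ has multiplicity at least $D^ne^{-o(n)}$ in $P_n$. Then $|\lambda_n|=o(n)$ by (2.5), and $\dim T_n=e^{o(n)}$ by (2.1).

*Step 2: summands.* For indecomposable $T$, let $(M:T)$ be its multiplicity as a summand of $M$. This is the rank of the composition pairing
$$\mathrm{Hom}_G(T,M)\times\mathrm{Hom}_G(M,T)\to\mathrm{End}_G(T)/\mathrm{rad}=\mathbb F.$$
For an exact sequence $0\to M'\to M\to M''\to0$, we claim that
$$(M:T)\ge(M':T)+(M'':T)-\dim\mathrm{Ext}^1_G(T,M')-\dim\mathrm{Ext}^1_G(M'',T).$$
Indeed, $\mathrm{Hom}_G(T,M')$ and $\mathrm{Hom}_G(M'',T)$ are orthogonal, so the pairing is block triangular. Its diagonal blocks are the pairings for $M'$ and $M''$, restricted in one variable to subspaces of codimension at most $\dim\mathrm{Ext}^1_G(M'',T)$ and $\dim\mathrm{Ext}^1_G(T,M')$ respectively. This proves the claim.

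The module $Y^{\otimes n}$ has a filtration with $2n+1$ steps and associated graded module $E^{\otimes n}$. Apply the claim repeatedly. Since $\mathrm{Ext}^1$ vanishes between $T_n$ and $P_n$, we obtain
$$(Y^{\otimes n}:T_n)\ge(P_n:T_n)-2n\bigl(\dim\mathrm{Ext}^1_G(T_n,M_n)+\dim\mathrm{Ext}^1_G(M_n,T_n)\bigr).$$

The induced module $\nabla(\mu)\supset L(\mu)$ has no first cohomology, so $\dim H^1(G,L(\mu))\le\dim\nabla(\mu)$. The weights of $T_n^*\otimes M_n$ and of its dual are $O(n)$. Hence both Ext groups have dimension at most
$$Cn^N\dim T_n\dim M_n\le D^ne^{-cn+o(n)}.$$
So $(Y^{\otimes n}:T_n)>0$ for large $n$. By Krull–Schmidt, $T_n\in\mathcal T_r$ is a summand of a tensor power of $W$. ∎

The next lemma makes this uniform in $r$.

**Lemma 3.2.** There is $c_1\in(0,1)$ such that for all large $r$ and all $x\ge0$ in $\mathcal I_r$,
$$\|\pi_{r+1}(xu^{p^{2r}})\|\ge c_1\|x\|.$$

*Proof.* Write $r=s+j$, where $j\ge1$ is a large constant chosen below, and put $m=p^{2s}$.

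*Step 1: a twisted Steinberg factor inside $\hat u^m$.* Fix a closed ball $\Omega$ in the open dominant chamber whose translates by the weights of $\mathrm{St}$ also lie in that chamber. Let $M$ be the direct sum of the Weyl modules $\Delta(\lambda)$ with
$$\lambda\in X\cap p^s\Omega,\qquad\lambda+p^s(p-1)\rho\in X(m).$$
Then $\dim M\asymp p^{s(l+N)}$ for large $s$. By Brauer's formula,
$$\operatorname{ch}(\mathrm{St}^{(s)}\otimes M)=\sum_{\lambda,\eta}\dim(\mathrm{St})_\eta\;\chi(\lambda+p^s\eta).$$
Each Weyl character has coefficient at most $p^N$ here. The weights $\lambda+p^s\eta$ lie in $X(m)$ and in $p^s$ times a fixed compact subset of the open chamber.

By Lemma 2.2(b), there is therefore $c_0\in(0,1)$, independent of $j$ and $s$, such that for large $s$ every Weyl coefficient of
$$g=c_0\,\frac{\operatorname{ch}(\mathrm{St}^{(s)}\otimes M)}{p^N\dim M}$$
is at most the corresponding value of $\max(a_m,0)$. Put
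$$f=\sum_{|\lambda|\le c_*p^r}\max(a_m(\lambda),0)\,\chi(\lambda).$$
For large $j$, the module $M$ is $r$-tame, and both $g$ and $f-g$ are nonnegative combinations of characters of $r$-tame Weyl modules. So both preserve positivity in $\mathcal I_r$.

*Step 2: the error.* Let $\epsilon=\|\hat u^m-f\|_r$. By (2.4) and Lemma 2.2(c), the terms with $|\lambda|\le c_*p^r$ contribute $o(1)$ as $s\to\infty$. By Lemmas 2.1 and 2.2(a), the remaining terms contribute at most
$$C_K\,p^{jN}p^{-sl}\sum_{|\lambda|>c_*p^r}e^{-(K-C)|\lambda|/p^s}$$
for any large $K$. Thus for every $K'>0$,
$$\epsilon\le C_{K'}e^{-K'p^j}+o(1)\qquad(s\to\infty),\tag{3.1}$$
with $C_{K'}$ independent of $j$ and $s$.

*Step 3: the gain.* Let $n=(p^{j+1}-1)/(p-1)\le2p^j$. We have
$$f^n\cdot x\ \ge\ g^n\cdot x=(c_0p^{-N})^n\,[(\mathrm{St}^{\otimes n})^{(s)}]\,x',$$
where $x'=([M]/\dim M)^nx$ is a nonnegative element of $\mathcal I_r$ of norm $\|x\|$. By highest weights, $\mathrm{St}_{j+1}$ is a summand of $\mathrm{St}^{\otimes n}$. By (2.2), $[\mathrm{St}_{j+1}^{(s)}]x'\in\mathcal I_{r+1}$.

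For large $r$ we have $\|\hat u^m\|_r=1$, so $\|\hat u^{mn}-f^n\|_r\le(1+\epsilon)^n-1$. Therefore
$$\|\pi_{r+1}(xu^{mn})\|\ge\Bigl((c_0p^{-N})^n-\bigl((1+\epsilon)^n-1\bigr)\Bigr)\|x\|.$$
Choose $K'>2\log(p^N/c_0)$ and then fix $j$ large. By (3.1), the bracket is at least $\frac12(c_0p^{-N})^n$ for all large $s$. Finally $mn\le p^{2r}$, and further multiplication by $u$ preserves $\mathcal I_{r+1}$. ∎

**Proposition 3.3.** For all $k,r\ge0$, we have $\|(1-\pi_r)u^k\|\le C\exp(-ck/p^{2r})$.

Taking $u=[W]/\dim W$ gives Theorem B.

*Proof.* Fix $r_0$ such that the modules in $u$ are $r_0$-tame and Lemma 3.2 holds for $r\ge r_0$. By Lemma 3.1 we may assume $r>r_0$. We may also assume $\tau=k/p^{2r}\ge1$.

After $\lfloor k/2\rfloor$ factors, the part outside $\mathcal I_{r_0}$ has norm at most $Ce^{-ck}$. Next, for $i=r-r_0,\dots,1$ in turn, use at most $2^{-i-1}k$ factors to pass from $\mathcal I_{r-i}$ to $\mathcal I_{r-i+1}$. This allows at least $2^{i-1}\tau-1$ applications of Lemma 3.2. The total norm left outside $\mathcal I_r$ is at most
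$$Ce^{-ck}+\sum_{i\ge1}(1-c_1)^{2^{i-1}\tau-1}\le Ce^{-c\tau}.\qquad∎$$

We use this through the following decomposition. Fix any $r_0$. For large $k$, let $r(k)$ be the largest integer with $p^{2r(k)}\le k/2$. Then
$$u^{\lfloor k/2\rfloor}=x_*+\sum_{r=r_0}^{r(k)}x_r,\qquad
\|x_*\|\le Ce^{-ck},\qquad\|x_r\|\le C\exp\bigl(-cp^{2(r(k)-r)}\bigr),\tag{3.2}$$
where all terms are nonnegative and $x_r\in\mathcal I_r$. To get $x_r$, apply $\pi_r-\pi_{r+1}$ if $r<r(k)$, and $\pi_r$ if $r=r(k)$.

**Proposition 3.4.** Fix $x\in\mathcal B_0$.

(a) If $\hat x$ vanishes to order $j$ on $\Gamma_u$, then $\|xu^k\|=O(k^{-j/2})$.

(b) If $A\hat x$ vanishes to order $N+j$ on $\{\zeta:\zeta^p\in\Gamma_u\}$, then $\|[\mathrm{St}]\,x\,(u^{(1)})^k\|=O(k^{-j/2})$.

*Proof.* Take $r_0$ so large that Lemma 2.1 applies for $r\ge r_0$ and all modules in $x$, $u$ and $u^{(1)}$ are $r_0$-tame.

(a) With $q=p^r$, Lemmas 2.1 and 2.2(a) give
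$$\|\hat x\hat u^{q^2}\|_r\le Cq^{-l-j}\sum_\lambda e^{-|\lambda|/q}\le Cq^{-j}.$$
By (2.4) and (3.2),
$$\|xu^k\|\le Ce^{-ck}+C\sum_rp^{-rj}\|x_r\|=O(k^{-j/2}).$$

(b) Twist (3.2) and multiply it by $[\mathrm{St}]$. By (2.2), $[\mathrm{St}]x_r^{(1)}\in\mathcal I_r$. Now repeat the proof of (a), applying Lemma 2.2(a) to the walk $u^{(1)}$. ∎

## 4. Counting summands

For $\mu\in X_r$ define additive functors on $G$-modules by
$$\mathcal S_r^\mu(M)=\mathrm{Hom}_{G_r}(L(\mu),M)^{(-r)},\qquad\mathcal S_r=\bigoplus_{\mu\in X_r}\mathcal S_r^\mu.$$
Put $\beta_r(M)=\dim\mathcal S_r(M)$, and extend all of these linearly to $\mathcal B_0$.

The $G_r$-socle of $M$ is $\bigoplus_\mu L(\mu)\otimes\mathcal S_r^\mu(M)^{(r)}$. So $\mathcal S_r$ kills no nonzero module, and we have
$$b(M)\le b(\mathcal S_rM)\le\beta_r(M)\le\dim M,\qquad
\mathcal S_r^\mu(M\otimes Y^{(r)})=\mathcal S_r^\mu(M)\otimes Y.\tag{4.1}$$

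Put $q=p^r$. Let $J_r(\lambda)$ be the $G_rT$-module induced from the character $\lambda$ of $B_rT$; in these two symbols $T$ is the maximal torus. Its character is $e^{\lambda-(q-1)\rho}\operatorname{ch}\mathrm{St}_r$ [J, II.9]. Decompose it into simple $G_rT$-characters:
$$\operatorname{ch}J_r(\lambda)=\sum_{\mu\in X_r,\ \eta\in X}n_{\mu,\eta}\operatorname{ch}L(\mu)\,e^{q\eta},\qquad n_{\mu,\eta}\ge0.$$
Only $\eta$ with $|\eta-\lambda/q|\le C$ occur. Multiplying by $e^{q\rho}$ and antisymmetrizing gives Jantzen's formula
$$\chi(\lambda)=\sum_{\mu,\eta}n_{\mu,\eta}\operatorname{ch}L(\mu)\,\chi(\eta)^{(r)}.\tag{4.2}$$

**Lemma 4.1.** For all large $r$, all $k\ge p^{2r}$, and all $G$-modules $P$ that are projective over $G_r$,
$$\beta_r([P]u^k)\le Cp^{-2\delta r}\dim P.$$
If $\Gamma_u=\{1\}$, then also $\beta_r([P]u^k)\ge cp^{-2\delta r}\dim P$.

*Proof.* By absorbing extra factors into $P$ and using linearity, we may assume $k=q^2$. Put $E=P\otimes\bigoplus_{\mu\in X_r}L(\mu)^*$. Steinberg's tensor product theorem gives $\dim E=\Lambda(1)^r\dim P$, so
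$$q^{-\dim G}\dim E=p^{-2\delta r}\dim P.$$

Since $E$ is projective over $G_r$, the function $\ell(Y)=\dim(E\otimes Y)^{G_r}$ is additive on exact sequences of $G_r$-modules. Hence
$$\beta_r([P]u^k)=\sum_\lambda a_k(\lambda)\,\ell(\Delta(\lambda)).$$

The regular module $\mathbb F[G_r]=\operatorname{ind}_{B_r}^{G_r}\mathbb F[B_r]$ is filtered by the modules $J_r(\lambda)|_{G_r}$ for $\lambda\in X/qX$, each occurring $q^N$ times. Therefore
$$\sum_{\lambda\in X/qX}\ell(J_r(\lambda))=q^{-N}\dim E.\tag{4.3}$$
By (4.2),
$$\ell(\Delta(\lambda))=\sum n_{\mu,\eta}\,\ell(L(\mu))\,\chi(\eta)(1),\qquad
\ell(J_r(\lambda))=\sum n_{\mu,\eta}\,\ell(L(\mu)).$$
So
$$0\le\ell(\Delta(\lambda))\le C(1+|\lambda|/q)^N\ell(J_r(\lambda)).\tag{4.4}$$
Lemma 2.2(a) gives $|a_k(\lambda)|\le Cq^{-l-N}e^{-|\lambda|/q}$. Summing over each class modulo $qX$ and using (4.3) proves the upper bound.

Now let $\Gamma_u=\{1\}$. Fix a weight $\nu$, independent of $r$, so deep in the dominant chamber that every $\eta$ in (4.2) is dominant when $\lambda\in q\nu+X_r$. For these $\lambda$ we have $\ell(\Delta(\lambda))\ge\ell(J_r(\lambda))$, and $a_k(\lambda)\ge cq^{-l-N}$ by Lemma 2.2(b). They represent all classes in $X/qX$, so they contribute at least $cq^{-\dim G}\dim E$.

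By Lemma 2.2(c), (4.3) and (4.4), the terms with $a_k(\lambda)<0$ contribute $o(1)\,q^{-\dim G}\dim E$, uniformly in $P$. This proves the lower bound. ∎

**Proposition 4.2.** Let $y\in\mathcal B$ and $k\ge1$. Under the hypotheses of Proposition 3.4(a) and (b) respectively,
$$\|xy\,u^k\|_\#\le Ck^{-\delta-j/2}\|y\|,\tag{4.5}$$
$$\|[\mathrm{St}]\,xy\,(u^{(1)})^k\|_\#\le Ck^{-\delta-j/2}\|y\|,\tag{4.6}$$
with $C$ independent of $y$ and $k$.

*Proof.* For any module $M$, (3.2), (4.1) and Lemma 4.1 give
$$b([M]u^k)\le C\dim M\Bigl(e^{-ck}+\sum_rp^{-2\delta r}\|x_r\|\Bigr)\le Ck^{-\delta}\dim M.$$
By (4.1) again,
$$b([M](u^{(1)})^k)\le b([\mathcal S_1M]u^k)\le Ck^{-\delta}\dim M.$$
By the triangle inequality, both $\|yu^k\|_\#$ and $\|y(u^{(1)})^k\|_\#$ are at most $Ck^{-\delta}\|y\|$. Apply these bounds to half of the $k$ factors and Proposition 3.4 to the other half. ∎

The next lemma is a variant of the argument behind Donkin's tensor product formula [D]. It does not require $P$ to be indecomposable over $G_r$, and this is why we need no restriction on $p$.

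**Lemma 4.3.** Let $P$ be a $G$-module that is injective over $G_r$ and whose weights have norm at most $\frac12c_*p^{r+s}$. Let $T\in\mathcal T_s$. Then $\mathcal S_r$ sends each indecomposable summand of $P\otimes T^{(r)}$ to an indecomposable module.

*Proof.* Restriction to the $G_r$-socle gives a $G$-equivariant algebra homomorphism
$$\mathrm{End}_{G_r}(P)^{(-r)}\longrightarrow\prod_\mu\mathrm{End}_{\mathbb F}(\mathcal S_r^\mu P).$$
It is surjective because $P$ is injective over $G_r$. Its kernel $\mathfrak n$ is nilpotent, since its elements lower the socle filtration.

By (2.3), $\mathfrak n$ is $s$-tame. So $\mathfrak n\otimes T\otimes T^*$ is tilting and has no first cohomology. Tensoring with $\mathrm{End}_{\mathbb F}(T)$ and taking invariants therefore gives a surjection
$$\mathrm{End}_G(P\otimes T^{(r)})\longrightarrow\prod_\mu\mathrm{End}_G(\mathcal S_r^\mu P\otimes T)$$
with nilpotent kernel. This is the map induced by $\mathcal S_r$, and it sends primitive idempotents to primitive idempotents. ∎

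**Proposition 4.4.** If $\Gamma_u=\{1\}$, then $b(u^k)\ge k^{-\delta-o(1)}$.

*Proof.* The modules $P=T((p^r-1)\rho+\mu)$, for $\mu\in X_r$, have weights $O(p^r)$. So we can fix $s$, independent of $r$ and $\mu$, such that Lemma 4.3 applies to $P$ and $\mathcal S_rP$ is $s$-tame.

Let $T(\lambda)\in\mathcal T_{r+s}$, and write $\lambda=(p^r-1)\rho+\mu+p^r\eta$ with $\mu\in X_r$. Then $T(\eta)\in\mathcal T_s$, and $T(\lambda)$ is a summand of $P\otimes T(\eta)^{(r)}$. By Lemma 4.3, $\mathcal S_rT(\lambda)$ is an indecomposable summand of the tilting module $\mathcal S_rP\otimes T(\eta)$. Its weights are $O(1+|\lambda|/p^r)$, so (2.1) gives
$$\beta_r(T(\lambda))\le Ce^{C|\lambda|/p^r}.$$

By Proposition 3.3, there is $K\ge2$ such that $k\ge Kp^{2r}$ implies $\|\pi_{r+s}u^{\lfloor k/2\rfloor}\|\ge\frac12$. For large $k$, take the largest $r$ with $k\ge Kp^{2r}$, and put
$$y=u^{\lceil k/2\rceil}\,\pi_{r+s}\bigl(u^{\lfloor k/2\rfloor}\bigr)=\sum_\lambda y_\lambda[T(\lambda)]\in\mathcal I_{r+s}.$$
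Then $0\le y\le u^k$, and Lemma 4.1 gives
$$cp^{-2\delta r}\le\beta_r(y)\le C\sum_\lambda y_\lambda e^{C|\lambda|/p^r}.$$
By (2.5), the terms with $|\lambda|>r^{2/3}p^r$ contribute $O(p^{rl}e^{-cr^{4/3}})=o(p^{-2\delta r})$. Hence
$$b(u^k)\ge b(y)\ge cp^{-2\delta r}e^{-Cr^{2/3}}=k^{-\delta-o(1)}.\qquad∎$$

## 5. Renormalization

### 5.1 A reference semigroup

Fix a faithful self-dual module $U_i$ for each simple factor of $G$, and put $u_i=[U_i]/\dim U_i$. Every positive definite Weyl-invariant form is uniquely $Q=\sum m_iQ_{u_i}$ with real $m_i>0$. Put
$$a=\sum m_i(u_i-1),\qquad H_t=\exp(ta)\in\mathcal B.$$
Then
$$\hat a(\exp i\xi)=-\tfrac12Q(\xi)+O(|\xi|^4).\tag{5.1}$$

Write $a=m_0(v-1)$, where $m_0=1+\sum m_i$ and $v=(1+\sum m_iu_i)/m_0$. The walk $v$ is admissible. Its weights include $0$ and generate $X$, so $\Gamma_v=\{1\}$.

For $t\ge0$, the element $H_t$ is the average of $v^n$ over a Poisson variable $n$ of mean $m_0t$. In particular $H_t\ge0$ and $\|H_t\|=1$. The probability that $n\notin[m_0t/2,2m_0t]$ is $O(e^{-ct})$. Consequently, for $t\ge1$:

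> Lemma 3.1 and Propositions 3.4, 4.2 and 4.4 hold with $u^k$, $k$, $\Gamma_u$ replaced by $H_t$, $t$, $\{1\}$.

The weights of an indecomposable module lie in one coset of the root lattice, so they take a common value at each $z\in Z$. Let $\tau_z$ multiply each basis element by this value. It is an algebra automorphism of $\mathcal B$ preserving both norms, and $\widehat{\tau_zx}(\zeta)=\hat x(z\zeta)$. Put
$$b^z=b\circ\tau_z,\qquad F_z(t)=b^z(H_t).$$
By (4.5), $F_z(t)=O(t^{-\delta})$.

The Weyl group fixes $Z$ pointwise and fixes no nonzero vector of $X_{\mathbb R}$. Therefore:

$(**)$ An element of $R$ that vanishes at a point of $Z$ vanishes there to order $2$.

Let $\mathbb T[p]$ be the $p$-torsion subgroup of $\mathbb T$. By the Chinese remainder theorem in $R$, we can fix $h\in\mathcal B_0$ such that $\hat h(1)=1$ and $\hat h$ vanishes to order $N+4$ at every other point of $Z\cup\mathbb T[p]$.

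**Proposition 5.1.** Let $W$ be almost faithful of dimension $d$, and take $Q=Q_W$. Then
$$d^{-k}b_k(W)=\sum_{z\in\Gamma_W}w(z)^{-k}F_z(k)+O(k^{-\delta-1/2}).$$
If $\operatorname{ch}W=\operatorname{ch}W^*$, the error is $O(k^{-\delta-1})$.

*Proof.* Let $u=[W]/d$, so that $\Gamma_u=\Gamma_W$. The character of $1-\sum_{z\in\Gamma_W}\tau_zh$ vanishes on $\Gamma_W$. Also $\tau_zu=w(z)u$ for $z\in\Gamma_W$. So $(**)$ and (4.5) give
$$b(u^k)=\sum_{z\in\Gamma_W}w(z)^{-k}\,b^z(hu^k)+O(k^{-\delta-1}).$$

Write $H_1=1+a+a^2y_0$ with $y_0\in\mathcal B$. Then
$$h(u^k-H_k)=\bigl(h(u-1-a)-ha^2y_0\bigr)\sum_{i=0}^{k-1}u^iH_{k-1-i}.$$
The character of $ha^2$ vanishes to order $4$ on $Z$. By (5.1), the character of $h(u-1-a)$ vanishes on $Z$ to order $j=3$, and to order $j=4$ if $\operatorname{ch}W=\operatorname{ch}W^*$.

In each term of the sum, either $i$ or $k-1-i$ is at least $(k-1)/2$. Apply (4.5) to the corresponding factor. This gives
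$$\|h(u^k-H_k)\|_\#=O(k^{1-\delta-j/2}).$$
Finally $\|(h-1)H_k\|_\#=O(k^{-\delta-1})$, by $(**)$ and (4.5). ∎

### 5.2 The scaling relation

**Proposition 5.2.** For $z\in Z$ and $t\ge1$,
$$F_z(p^2t)=p^{-\dim G}\Lambda(z)\,F_{z^p}(t)+O(t^{-\delta-1}).$$

*Proof.* We may assume that $t$ is large. Put $h'=p^{-N}[\mathrm{St}]h$. Its character has value $1$ at the identity, so
$$\|(1-h')H_{p^2t}\|_\#=O(t^{-\delta-1}).$$

*Step 1: passing to the Frobenius twist.* Let $x=h(p^2a-a^{(1)})$. Duhamel's formula gives
$$h'(H_{p^2t}-H_t^{(1)})=p^{-N}\int_0^t[\mathrm{St}]\,x\,H_{p^2\sigma}H^{(1)}_{t-\sigma}\,d\sigma.$$
By (5.1), $\hat x$ vanishes to order $4$ at $1$. By the choice of $h$, it follows that $A\hat x$ vanishes to order $N+4$ on all of $\mathbb T[p]$.

Use (4.5) for $\sigma\ge t/2$ and (4.6) for $\sigma\le t/2$. In both ranges the integrand is $O(t^{-\delta-2})$ in the norm $\|\cdot\|_\#$. Hence
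$$F_z(p^2t)=b^z(h'H_t^{(1)})+O(t^{-\delta-1}).\tag{5.2}$$

*Step 2: removing the twist.* The finitely many modules $P$ occurring in $h'$ are injective over $G_1$. Fix $s$ so that Lemma 4.3 applies to all of them with $r=1$.

Let $T\in\mathcal T_s$, and let $Y$ be an indecomposable summand of $P\otimes T^{(1)}$. By that lemma, $\mathcal S_1^\mu Y\ne0$ for exactly one $\mu$, and this module is indecomposable. Since $L(\mu)\otimes(\mathcal S_1^\mu Y)^{(1)}\subset Y$, we have $b^z([Y])=e^\mu(z)\,b^{z^p}([\mathcal S_1^\mu Y])$. Summing over $Y$ gives
$$b^z([P][T]^{(1)})=\sum_{\mu\in X_1}e^\mu(z)\,b^{z^p}([\mathcal S_1^\mu P][T]).$$
Since $\|(1-\pi_s)H_t\|=O(e^{-ct})$, it follows that
$$b^z(h'H_t^{(1)})=\sum_{\mu\in X_1}e^\mu(z)\,b^{z^p}\bigl(\mathcal S_1^\mu(h')H_t\bigr)+O(e^{-ct}).$$
Let $d_\mu$ be the value at $1$ of the character of $\mathcal S_1^\mu(h')$. By $(**)$ and (4.5), we may replace $\mathcal S_1^\mu(h')$ by this scalar:
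$$b^z(h'H_t^{(1)})=\sum_{\mu\in X_1}e^\mu(z)\,d_\mu\,F_{z^p}(t)+O(t^{-\delta-1}).\tag{5.3}$$

*Step 3: computing $d_\mu$.* Let $\mathrm{mult}:R\to\mathbb C$ be the linear functional that gives the multiplicity of $\mathrm{St}$ as a $G_1$-composition factor. Since $\mathrm{St}$ is self-dual, simple and projective over $G_1$,
$$d_\mu=\mathrm{mult}\bigl(p^{-N}\hat h\operatorname{ch}L(\mu)^*\bigr).$$

The module $J_1(\lambda)$ has the same dimension as $\mathrm{St}$. So it has $\mathrm{St}\otimes p\eta$ as a composition factor exactly when $\lambda+\rho=p(\eta+\rho)$. By (4.2), $\mathrm{mult}(\chi(\lambda))$ equals $\chi(\eta)(1)$ in that case, and is zero if $\lambda+\rho\notin pX$.

Checking on the basis $\chi(\lambda)$, we conclude that for $f\in R$ and regular $\xi$,
$$\mathrm{mult}(f)=\lim_{\sigma\to0}\ p^{-l}\sum_{\zeta\in\mathbb T[p]}\frac{(Af)(\zeta\exp i\sigma\xi)}{A(\exp ip\sigma\xi)}.$$
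For $f=p^{-N}\hat h\operatorname{ch}L(\mu)^*$, the terms with $\zeta\ne1$ tend to zero. The term $\zeta=1$ gives
$$d_\mu=p^{-l-N}f(1)=p^{-\dim G}\dim L(\mu).$$
Since $\sum_\mu e^\mu(z)\dim L(\mu)=\Lambda(z)$, equations (5.2) and (5.3) finish the proof. ∎

### 5.3 Proof of Theorem A

Put $f_z(t)=t^\delta F_z(t)$ and $\varphi(z)=\Lambda(z)/\Lambda(1)$. Since $p^{-2\delta}=p^{-\dim G}\Lambda(1)$, Proposition 5.2 reads
$$f_z(p^2t)=\varphi(z)f_{z^p}(t)+O(t^{-1}).\tag{5.4}$$

*The amplitude.* For $z=1$, the errors in (5.4) are summable along geometric progressions. So
$$\omega_Q(t)=\lim_{n\to\infty}f_1(p^{2n}t)$$
exists, is nonnegative and multiplicatively $p^2$-periodic, and satisfies $f_1(t)=\omega_Q(t)+O(t^{-1})$. Replacing $Q$ by $cQ$ replaces $H_t$ by $H_{ct}$. This gives $\omega_{cQ}(t)=c^{-\delta}\omega_Q(ct)$.

*Positivity.* If $\omega_Q(t_0)=0$, then $F_1(t)=O(t^{-\delta-1})$ along $t=p^{2n}t_0$. This contradicts the bound $F_1(t)\ge t^{-\delta-o(1)}$ from Proposition 4.4.

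*Analyticity.* By Proposition 3.4, $\|aH_t\|\le C/t$ for $t\ge1$, and the same bound is trivial for $0<t<1$. So for $t\ge2$ and $n\ge1$, (4.5) with $x=1$ gives
$$\Bigl|\frac{d^nF_1}{dt^n}(t)\Bigr|\le\|(aH_{t/2n})^nH_{t/2}\|_\#\le Ct^{-\delta}(2Cn/t)^n.$$
By Taylor expansion, the entire function $F_1$ is $O(|t|^{-\delta})$ at infinity in a sector around the positive axis. Vitali's theorem, applied to the functions $f_1(p^{2n}t)$, shows that $\omega_Q$ is real-analytic.

*The other central elements.* If $z$ has $p$-power order, finitely many applications of (5.4) give
$$f_z(t)=\gamma(z)\omega_Q(t)+O(t^{-1}).\tag{5.5}$$
The remaining elements of $Z$ form a set stable under $z\mapsto z^p$. On this set $\gamma=0$ and $|\varphi|\le p^{-2\varepsilon}$, for some $\varepsilon\in(0,\frac12]$ depending only on $G$ and $p$. Let $\Psi(t)$ be the maximum of $t^\varepsilon|f_z(t)|$ over this set. Then (5.4) gives
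$$\Psi(p^2t)\le\Psi(t)+O(t^{\varepsilon-1}),$$
so $\Psi$ is bounded on $[1,\infty)$.

Thus $f_z(t)=\gamma(z)\omega_Q(t)+O(t^{-\varepsilon})$ for all $z\in Z$. Proposition 5.1 now gives
$$d^{-k}k^\delta b_k(W)=\kappa_W(k)\,\omega_{Q_W}(k)+O(k^{-\varepsilon}).$$

*The factor $\kappa_W$.* The restriction of $w$ to the finite group $\Gamma_W$ is a character, so $\kappa_W$ is periodic. If $p\nmid|\Gamma_W|$, only $z=1$ contributes, and $\kappa_W=1$.

Every coset of the root lattice contains a dominant weight that is zero or minuscule on each simple factor, and such a weight lies in $X_1$. Hence $\varphi$ is a convex combination of the characters of $Z$ in which every character occurs. The function $z\mapsto\gamma(z^p)$ is a limit of products of convex combinations of characters, so it is itself such a combination.

Therefore $\gamma(z)=\varphi(z)\gamma(z^p)$ contains every character of $Z$ with a positive coefficient. By orthogonality, $\kappa_W(k)/|\Gamma_W|$ is the sum of the coefficients of the characters that restrict to $w^k$ on $\Gamma_W$. So $\kappa_W(k)>0$.

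By periodicity, $\kappa_W(k)\,\omega_{Q_W}(k)$ is bounded below by a positive constant. The additive error above is therefore also a relative error. ∎

### 5.4 Proof of Theorem C

Here $Z=\{\pm1\}$ and $\Lambda(1)=p(p+1)/2$, so $\delta=\delta_p$. Define $f_{\pm1}$ using $Q_V$. We have $kQ_W=tQ_V$, and every $\mathrm{SL}_2$-character is self-dual. So Proposition 5.1 gives
$$d^{-k}t^\delta b_k(W)=f_1(t)+\iota^kf_{-1}(t)+O(k^{-1}),$$
and we know that $f_1(t)=\omega(t)+O(t^{-1})$.

If $p=2$, then $\gamma(-1)=(1-2)/3=-1/3$, and (5.5) gives the result.

If $p$ is odd, then $\Lambda(-1)=1-2+\dots+p=(p+1)/2$, so $\varphi(-1)=1/p$. By (5.4), the function $g(t)=t^{1/2}f_{-1}(t)$ satisfies $g(p^2t)=g(t)+O(t^{-1/2})$. Hence $g(p^{2n}t)$ converges locally uniformly to a continuous, multiplicatively $p^2$-periodic function $\omega_-$, and
$$f_{-1}(t)=t^{-1/2}\omega_-(t)+O(t^{-1}).\qquad∎$$

**Remark.** For odd $p$, the function $\omega_-$ is not identically zero, so the relative error $O(k^{-1/2})$ in [LS] is optimal. To see this, let $\Theta(z)=\sum_k2^{-k}b_k(V)z^k$. It is shown in [LS, §4.2] that $|\Theta(z)-2|\asymp(1+z)^{\delta-1/2}$ as $z\downarrow-1$, where $\frac12<\delta<1$. If $\omega_-$ were zero, then $(1-z)\Theta(z)$ would have coefficients $O(k^{-\delta-1})$. It would then be Hölder continuous of exponent $\delta$ on $[-1,0]$, a contradiction.

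## References

- **[Bi]** P. Biane, *Estimation asymptotique des multiplicités dans les puissances tensorielles d'un $\mathfrak g$-module*, C. R. Acad. Sci. Paris Sér. I 316 (1993), 849–852.
- **[BK]** R. M. Bryant, L. G. Kovács, *Tensor products of representations of finite groups*, Bull. London Math. Soc. 4 (1972), 133–135.
- **[BS]** D. Benson, P. Symonds, *The non-projective part of the tensor powers of a module*, arXiv:1902.02895.
- **[CEO]** K. Coulembier, P. Etingof, V. Ostrik, *Asymptotic properties of tensor powers in symmetric tensor categories*, arXiv:2301.09804.
- **[CEOT]** K. Coulembier, P. Etingof, V. Ostrik, D. Tubbenhauer, *Fractal behavior of tensor powers of the two dimensional space in prime characteristic*, arXiv:2405.16786.
- **[COT]** K. Coulembier, V. Ostrik, D. Tubbenhauer, *Growth rates of the number of indecomposable summands in tensor powers*, Algebr. Represent. Theory 27 (2024), 1033–1062.
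- **[D]** S. Donkin, *On tilting modules for algebraic groups*, Math. Z. 212 (1993), 39–60.
- **[E]** K. Erdmann, *Symmetric groups and quasi-hereditary algebras*, in: Finite Dimensional Algebras and Related Topics, Kluwer, 1994, 123–161.
- **[J]** J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
- **[L1]** M. Larsen, *Bounds for $\mathrm{SL}_2$-indecomposables in tensor powers of the natural representation in characteristic 2*, arXiv:2405.16015.
- **[L2]** M. Larsen, *Tensor power asymptotics for linearly reductive groups*, arXiv:2512.22985.
- **[LS]** A. Lahiri, N.-H. Sheu, *Asymptotics for number of indecomposable components of tensor powers of the natural $\mathrm{SL}_2$-module in odd characteristic*, arXiv:2609.37706.
- **[M]** J. S. Milne, *Algebraic Groups*, Cambridge Univ. Press, 2017.
- **[OT]** J. O'Sullivan, D. Tubbenhauer, *Growth problems of quantum groups*, arXiv:2511.06737.
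- **[S]** N.-H. Sheu, *Fractal behavior of tensor powers of tilting modules of $\mathrm{SL}_2$*, arXiv:2512.24317.
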